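\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Sp{\mathbb{S}}
\def\RP{\mathbb{RP}}
\def\Dil{\operatorname{Dil}}
\def\Area{\operatorname{Area}}
\def\pt{\mathrm{pt}}
\def\a{\alpha}
\def\e{\varepsilon}

\begin{document}

\title{Maps between spheres with $2$-dilation less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a self map of $\Sp^n$ with $2$-dilation less than two is homotopic to a constant or to an isometry, provided $n$ is even or $n=3$. The constant two is optimal. For the other odd $n$ the degree satisfies a congruence, which gives the same conclusion when the $2$-dilation is less than $2^{1-4/n}$. We also prove that maps from $\Sp^{n+1}$ and $\Sp^{n+2}$ to $\Sp^n$ with $2$-dilation less than two are homotopically trivial. The thresholds previously available for these problems tend to one as $n\to\infty$. The proof combines Morse theory for families of two-spheres with a self-intersection formula in real $K$-theory.
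\end{abstract}

\maketitle

\section{Introduction}

Let $f:\Sp^m\to\Sp^n$ be a smooth map between unit spheres, and let $\lambda_1\ge\lambda_2\ge\cdots$ be the singular values of $df$. The $2$-dilation $\Dil_2(f)=\max\lambda_1\lambda_2$ is the largest factor by which $f$ stretches areas. Gromov \cite{Gr96} asked how it restricts the homotopy class of $f$, and showed that $f$ is homotopically trivial if $\Dil_2(f)$ is below a constant $\e(m,n)$. Guth \cite{Gu} showed that this fails for the $3$-dilation.

The explicit results come from graphical mean curvature flow. Tsui-Wang \cite{TW} proved that $f$ is homotopically trivial if $\Dil_2(f)<1$. For $m\ge n$, Tsai-Tsui-Wang \cite{TTW} weakened the assumption to
\begin{equation}\label{e-TTW}
\Dil_2(f)<\frac{2m-n-1}{n-1}.
\end{equation}
Lee-Tam-Wan \cite{LTW} settled the borderline case. In particular, a self map of $\Sp^n$, $n\ge3$, with $\Dil_2\le1$ is homotopically trivial or an isometry.

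One would like to know where the next homotopy classes appear. For the Lipschitz constant the answer is classical: a map between spheres with Lipschitz constant less than two is homotopic to a constant or to an isometry, in all dimensions. See \cite{Ol}, \cite[Chapter 2]{Gr99} and \cite{PT} for this circle of results. A bound on the $2$-dilation gives no control on lengths, and much less has been known. For self maps there is the volume estimate
\begin{equation}\label{e-volume}
|\deg f|\le\Dil_2(f)^{n/2},
\end{equation}
which excludes degree two only when $\Dil_2(f)<2^{2/n}$. For fixed $m-n$, the right side of \eqref{e-TTW} also tends to one as $n\to\infty$. Our first theorem shows that the gap does not close up, and determines it exactly in even dimensions. Put
$$
\phi(n)=\#\{s:\ 0<s\le n,\ s\equiv0,1,2,4\ (\mathrm{mod}\ 8)\}.
$$
For odd $n$ this is $\frac{n-1}2$ if $n\equiv7\pmod 8$, and $\frac{n+1}2$ otherwise.

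\begin{thm}\label{t-intro-1}
Let $f:\Sp^n\to\Sp^n$, $n\ge2$, be a smooth map of degree $d$ with $\Dil_2(f)<2$.
\begin{enumerate}
\item[(i)] If $n$ is even or $n=3$, then $d\in\{0,1,-1\}$. Equivalently, $f$ is homotopic to a constant or to an isometry.
\item[(ii)] If $n$ is odd, then $2^{\phi(n)}$ divides $d^3-d$. If in addition $\Dil_2(f)<2^{1-4/n}$, then $d\in\{0,1,-1\}$.
\end{enumerate}
\end{thm}

The map which doubles one angular coordinate shows that the constant two cannot be improved. In fact we obtain the following in both parities.

\begin{cor}\label{c-intro}
For every $n\ge2$, the infimum of the $2$-dilation among smooth self maps of $\Sp^n$ of degree two is equal to $2$.
\end{cor}

The second theme is the case $m>n$. Here the degree is replaced by the $KO$-degree $\kappa(f)\in KO^{n-m}(\pt)$, that is, the image of the stable class of $f$ under the unit map of real $K$-theory. It is nonzero on the generators $\eta$ and $\eta^2$ of the first two stable stems. By Adams \cite{Ad66}, it is nonzero on some class in every stem congruent to $1$ or $2$ modulo $8$.

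\begin{thm}\label{t-intro-2}
Let $m>n\ge3$ and let $f:\Sp^m\to\Sp^n$ be a smooth map with $\Dil_2(f)<2$. Then $\kappa(f)=0$. In particular, $f$ is homotopically trivial if $m=n+1$ or $m=n+2$.
\end{thm}

For these two values of $m$, the constants in \eqref{e-TTW} are $\frac{n+1}{n-1}$ and $\frac{n+3}{n-1}$. Apart from the use of \eqref{e-volume}, our proofs need no pointwise bound. It is enough that the image of every round two-sphere has area less than $8\pi$. See Theorem \ref{t-main} for this stronger form.

Some cases are not settled here. For odd $n\ge5$ and $\Dil_2(f)<2$, we do not exclude a few degrees of size comparable to $2^{n/2}$; see Remark \ref{r-left}. We do not claim that the constant in Theorem \ref{t-intro-2} is optimal, and that theorem says nothing about classes with $\kappa=0$.

Since $\Dil_2(f)$ may exceed the range in which the flows of \cite{TW,TTW,LTW} preserve it, we deform the restrictions of $f$ to all round two-spheres instead of $f$ itself. No harmonic two-sphere in $\Sp^n$ has area strictly between $4\pi$ and $8\pi$. Hence this family can be pushed down to area just above $4\pi$. At that level every member is either canonically contractible or close to a conformal map onto a great sphere. Members of the second kind behave like an embedded cycle in the parameter space. If $m=n$, the class of this cycle is linear in $d$, so its triple self-intersection is cubic in $d$. But that self-intersection can also be computed from the stable normal bundle, and the result is linear in $d$. This forces $d^3=d$, rationally for even $n$ and modulo a large power of two for odd $n$.

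The use of families of surfaces in the study of $k$-dilation goes back to \cite{Gr96,Gu}. The analytic tools are the $\a$-energy of Sacks-Uhlenbeck \cite{SU} and the conformal balancing of Hersch \cite{He}. The use of exterior powers in $KO$-theory as an obstruction is in the spirit of Atiyah's non-immersion theorems \cite{At62}.

Section 2 collects the preliminaries on two-spheres of low energy and on $K$-theory. Section 3 has three parts: the deformation of families, the relation in $KO$-theory, and the deduction of the theorems above.

\section{Preliminaries: two-spheres of low energy and real $K$-theory}

For $u:\Sp^2\to\Sp^n$ and $\a>1$, let
$$
E(u)=\frac12\int_{\Sp^2}|du|^2,\qquad
E_\a(u)=\frac12\int_{\Sp^2}\big((1+|du|^2)^\a-1\big)\ \ge E(u).
$$
The area of a map is always counted with multiplicity. A totally geodesic isometric embedding has energy and area $4\pi$.

\subsection{Critical values of the $\a$-energy}

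A harmonic map $\Sp^2\to\Sp^n$ is weakly conformal. By Calabi \cite{Ca} and Barbosa \cite{Ba}, its energy is an integer multiple of $4\pi$. We also use the following results of \cite[\S\S2--4]{SU}.

\begin{enumerate}
\item[(a)] $E_\a$ is a $C^2$ function on the complete Finsler manifold $W^{1,2\a}(\Sp^2,\Sp^n)$ and satisfies the Palais-Smale condition. Its critical points are smooth.
\item[(b)] Let $\a_j\to1$ and let $u_j$ be critical for $E_{\a_j}$, with $E_{\a_j}(u_j)$ bounded. Then a subsequence converges, locally in $C^1$ away from a finite set $\mathcal S$, to a harmonic map $u:\Sp^2\to\Sp^n$. For each $p\in\mathcal S$ there is a nonconstant harmonic two-sphere $w_p$ such that $\liminf E(u_j|_U)\ge E(w_p)$ for every neighborhood $U$ of $p$.
\end{enumerate}

For the target $\Sp^2$, results of the following type are due to Lamm-Malchiodi-Micallef \cite{LMM}. The balancing argument in the proof is also known; see for example \cite{GZ}. We include the details.

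\begin{lma}\label{l-gap}
Let $0<\delta<\pi$. If $\a>1$ is sufficiently close to $1$, then $E_\a$ has no critical value in $[4\pi+\delta,8\pi-\delta]$.
\end{lma}

\begin{proof}
Otherwise there are $\a_j\to1$ and critical points $u_j$ with $E_{\a_j}(u_j)$ in this interval. Apply (b). Then $E(u)+4\pi\,\#\mathcal S\le8\pi-\delta$. If $\mathcal S$ is empty, then $E_{\a_j}(u_j)\to E(u)\in\{0,4\pi\}$, which is impossible. Hence $\mathcal S=\{p\}$ and $u$ is constant.

Let $h(x)=\langle x,p\rangle$ and $\Gamma(s)=(1+s)^{\a_j}-1$. The flow of $\nabla h$ is conformal, since $\nabla^2h=-h\,g_{\Sp^2}$. Differentiating $E_{\a_j}$ along the composition of $u_j$ with this flow gives
$$
\int_{\Sp^2}h\,\big(s\Gamma'(s)-\Gamma(s)\big)=0,\qquad s=|du_j|^2.
$$
Now $s\Gamma'-\Gamma=\a_j(\a_j-1)\Psi_j(s)$, where $\Psi_j(s)=\int_0^s\sigma(1+\sigma)^{\a_j-2}d\sigma$. Thus
\begin{equation}\label{e-balance}
\int_{\Sp^2}h\,\Psi_j(|du_j|^2)=0.
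\end{equation}
For $1<\a_j\le2$ we have $0\le\Psi_j(s)\le s^2/2$ and $\Psi_j(s)\ge s-\log(1+s)\ge s/2-1$. Consider the cap $C=\{h\ge\frac12\}$, which has area $\pi$. Outside $C$ we have $du_j\to0$ uniformly, so the contribution to \eqref{e-balance} tends to zero. The contribution of $C$ is at least $\frac12(E(u_j|_C)-\pi)\ge\frac{3\pi}2-o(1)$. This contradicts \eqref{e-balance}.
\end{proof}

\subsection{The conformally natural extension}

Let $\mathbb B\subset\R^3$ be the open unit ball. For a continuous map $u:\Sp^2\to\R^{n+1}$, define
$$
Pu(z)=\frac1{4\pi}\int_{\Sp^2}u(x)\,k_z(x)\,dA(x),\qquad
k_z(x)=\Big(\frac{1-|z|^2}{|x-z|^2}\Big)^2,\quad z\in\mathbb B.
$$
If $\varphi$ is a M\"obius transformation of $\mathbb B$ with $\varphi(0)=z$, then $\varphi_*dA=k_z\,dA$. It follows that $P(u\circ\varphi)=(Pu)\circ\varphi$. The map $Pu$ is smooth in $\mathbb B$ and extends continuously to $\overline{\mathbb B}$ with boundary value $u$. This extension depends continuously on $u\in C^0$. Since $k_z(x)=1+4\langle x,z\rangle+O(|z|^2)$, a linear map $L:\R^3\to\R^{n+1}$ satisfies $d(PL)_0=\frac43L$.

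\begin{lma}\label{l-zero}
There is $\delta_0>0$ with the following property. If $u\in W^{1,2}(\Sp^2,\Sp^n)$ is continuous and $E(u)\le4\pi+\delta_0$, then $Pu$ has at most one zero, and the differential of $Pu$ at a zero is injective.
\end{lma}

\begin{proof}
We first consider any sequence $u_j:\Sp^2\to\Sp^n$ with mean zero and $\limsup E(u_j)\le4\pi$. It satisfies
$$
\int_{\Sp^2}\big(|du_j|^2-2|u_j|^2\big)=2E(u_j)-8\pi\le o(1).
$$
The first two positive eigenvalues of $\Sp^2$ are $2$ and $6$. Hence the part of $u_j$ orthogonal to the linear functions tends to zero in $W^{1,2}$. A subsequence therefore converges in $W^{1,2}$ to a linear map $L$. Since $|u_j|=1$, $L$ is an isometric embedding. In particular $\frac12|du_j|^2\to1$ in $L^1$.

Suppose the lemma is false. By conformal invariance, there are $u_j$ with $\limsup E(u_j)\le4\pi$ and $Pu_j(0)=0$, such that either $d(Pu_j)_0$ is not injective or $Pu_j$ has another zero $z_j$. Pass to a subsequence as above. Then $Pu_j\to PL$ in $C^1_{\rm loc}(\mathbb B)$. For large $j$, the differential $d(Pu_j)_0$ is thus injective, and $Pu_j$ is injective on a fixed neighborhood of $0$. So the second alternative holds, with $|z_j|\ge\rho>0$.

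Choose M\"obius transformations with $\varphi_j(0)=z_j$. The maps $u_j\circ\varphi_j$ also have mean zero, so their energy densities subconverge to $1$ in $L^1$. As $\varphi_j$ pushes the energy measure of $u_j\circ\varphi_j$ forward to that of $u_j$, we get $\|k_{z_j}-1\|_{L^1}\to0$ along a subsequence. But $\|k_z-1\|_{L^1}$ is continuous and positive for $z\ne0$, and tends to $8\pi$ as $|z|\to1$. This is a contradiction.
\end{proof}

\subsection{A class in real $K$-theory}

For a real vector bundle $W$ of rank $k$ over a compact space $Y$, write
$$
\Lambda(W)=\sum_{i=0}^k(-1)^i[\Lambda^iW]\in KO(Y).
$$
Exterior powers are operations on $KO(Y)$. So $\Lambda(W)$ depends only on the rank and on $[W]\in KO(Y)$. Moreover $\Lambda(W\oplus W')=\Lambda(W)\Lambda(W')$, and $\Lambda$ vanishes on the trivial line bundle.

We use Atiyah's $KR$-theory of spaces with involution \cite{At66}. For the trivial involution, $KR(Y)=KO(Y)$. Give $W_\C=W\otimes\C$ the involution of complex conjugation. By \cite[\S2]{At66}, the compactly supported group $KR_c(W_\C)$ is a free $KO(Y)$-module on a Thom class $\beta_W$. Thom classes are multiplicative, and $\beta_W$ restricts to $\Lambda(W)$ on the zero section.

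Let $G$ be the Grassmannian of unoriented $3$-planes in $\R^{m+1}$. Let $\gamma$ be its tautological bundle and let $\nu=\gamma^\perp$. Denote by $\ell$ the tautological line bundle of $\RP^m$.

\begin{lma}\label{l-push}
For $m\ge3$ there is a $KO^*(\pt)$-linear map $I:KO^*(G)\to KO^*(\RP^m)$ such that
$$
I(\Lambda(\nu))=1+(-1)^m\ell.
$$
\end{lma}

\begin{proof}
Let $V=\R^m$ and $Q=\{[w]\in\mathbb P(V_\C):w\cdot w=0\}$. This is a smooth quadric of complex dimension $k=m-2$. It carries an action of $O(m)$ commuting with complex conjugation. A point $[w]$ determines the $2$-plane $\Pi$ spanned by the real and imaginary parts of $w$. Let $X\to\RP^m$ be the bundle with fiber $Q$ associated with $\ell^\perp$. Define $j:X\to G$ by $j(\ell,[w])=\ell\oplus\Pi$. This map is invariant under conjugation, so it induces $j^*:KO^*(G)\to KR^*(X)$.

The fiberwise Dolbeault operator with coefficients in a Real bundle on $X$ commutes with an antilinear involution. Its family index therefore defines a $KO^*(\pt)$-linear map $KR^*(X)\to KO^*(\RP^m)$; compare \cite{At68}. Let $I$ be the composition of $j^*$ with this map.

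The bundle $j^*\nu_\C$ is associated with the $O(m)$-equivariant bundle $W=\Pi^\perp_\C$ on $Q$. So $I(\Lambda^p\nu)$ is associated with a virtual real representation of $O(m)$, whose complexification is the equivariant Dolbeault index $\chi(Q,\Lambda^pW)$. A virtual real representation is determined by its complexification. It thus suffices to compute these indices.

Let $H=\mathcal O_Q(1)$, and let $S^i$ be the $i$-th symmetric power of $V_\C$, with $S^i=0$ for $i<0$. We use the exact sequence $0\to\mathcal O(i-2)\to\mathcal O(i)\to H^i\to0$ on $\mathbb P(V_\C)$. Together with the cohomology of projective space, it gives
$$
\chi(H^i)=
\begin{cases}
S^i-S^{i-2},&i\ge0,\\
0,&-k<i<0,\\
(-1)^k\det V,&i=-k.
\end{cases}
$$
As smooth equivariant bundles, $V_\C=W\oplus H\oplus H^{-1}$. Writing $\Lambda_t=\sum t^p\Lambda^p$, we obtain the identity of power series
$$
\Lambda_t(W)=\frac{\Lambda_t(V_\C)}{(1+tH)(1+tH^{-1})}
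=\frac{\Lambda_t(V_\C)}{1-t^2}\sum_{i\in\Z}(-t)^{|i|}H^i .
$$
Since $\sum_{i\ge0}(-t)^i(S^i-S^{i-2})=(1-t^2)/\Lambda_t(V_\C)$, it follows that
$$
\chi(\Lambda_tW)=1+t^k\det V+O(t^{k+1}).
$$
The left side is a polynomial of degree at most $k$, so the error term is zero. Put $t=-1$ and use $\det(\ell^\perp)\cong\ell$.
\end{proof}

\begin{lma}\label{l-RP}
Let $m\ge2$.
\begin{enumerate}
\item[(i)] In $KO(\RP^m)$, the class $1+\ell$ has infinite order and $1-\ell$ has order $2^{\phi(m)}$.
\item[(ii)] If $\kappa\in KO^*(\pt)$ is a nonzero homogeneous torsion element, then $\kappa\cdot(1\pm\ell)\ne0$ in $KO^*(\RP^m)$.
\end{enumerate}
\end{lma}

\begin{proof}
The class $1+\ell$ has rank two. The order of $1-\ell$ was computed by Adams \cite[Theorem 7.4]{Ad62}. This proves (i).

In (ii) we may assume by periodicity that $\kappa$ is $\eta$ or $\eta^2$. As $2\eta=0$, the sign is irrelevant. On $\RP^1$ the class $1-\ell$ generates $\widetilde{KO}(\Sp^1)=KO^{-1}(\pt)$. So $\eta(1-\ell)$ restricts to $\eta^2\ne0$ there, and is nonzero on $\RP^2$. In Bott's exact sequence
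$$
K^{-3}(\RP^2)\longrightarrow KO^{-1}(\RP^2)\xrightarrow{\ \eta\ }KO^{-2}(\RP^2),
$$
the first group vanishes. Hence $\eta^2(1-\ell)$ is nonzero on $\RP^2$ as well.
\end{proof}

\section{Proof of the Main Theorems}

\subsection{Families of two-spheres with area less than $8\pi$}

Let $N$ be a compact metric space and let $\gamma\to N$ be a Euclidean vector bundle of rank three. Write $S(\gamma)$ and $D(\gamma)$ for its unit sphere bundle and closed unit ball bundle. We call $F:S(\gamma)\to\Sp^n$ a \emph{family of two-spheres} if its restrictions $F_b$ to the fibers are smooth and, in local trivializations, depend continuously on $b\in N$ in the $C^\infty$ topology.

\begin{prop}\label{p-family}
Let $F$ be a family of two-spheres with $\Area(F_b)<8\pi$ for all $b\in N$. Then there is a continuous map $A:D(\gamma)\to\R^{n+1}$ with the following properties.
\begin{enumerate}
\item[(i)] $A$ maps $S(\gamma)$ to $\Sp^n$, and $A|_{S(\gamma)}$ is homotopic to $F$. If $F_b$ is constant, then the homotopy is stationary over $b$ and $A_b$ is the same constant.
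\item[(ii)] The zero set $Z$ of $A$ projects homeomorphically onto a compact set $Y\subset N$.
\item[(iii)] There is a fiberwise injective linear map $L:\gamma|_Y\to\R^{n+1}$ such that $F$ and $L$ are homotopic as maps $S(\gamma)|_Y\to\R^{n+1}\setminus\{0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: from area to energy.} Let $g_0$ be the round metric on the fibers. For $t\in[0,1]$ put $g_{b,t}=tF_b^*g_{\Sp^n}+\e g_0$. By compactness we can fix $\e>0$ such that $g_{b,1}$ has area less than $8\pi$ for every $b$.

Consider the orientation preserving conformal diffeomorphisms from $(S(\gamma)_b,g_0)$ to $(S(\gamma)_b,g_{b,t})$. The uniformization of $\Sp^2$ depends continuously on the conformal structure in the $C^\infty$ topology \cite{EE}. So these diffeomorphisms form a locally trivial bundle over $N\times[0,1]$, with the M\"obius group as fiber. The identity is a section over $N\times\{0\}$. By the covering homotopy property, it extends to a section $\Phi_{b,t}$. The family $F'_b=F_b\circ\Phi_{b,1}$ is homotopic to $F$. Conformal invariance of the energy gives
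$$
E(F'_b)=\frac12\int\operatorname{tr}_{g_{b,1}}(F_b^*g_{\Sp^n})\,dA_{g_{b,1}}\le\Area(g_{b,1})<8\pi .
$$

\emph{Step 2: lowering the energy.} Let $\delta_0$ be as in Lemma \ref{l-zero}. Choose $0<\delta<\min\{\pi,\delta_0/2\}$ with $E(F'_b)\le8\pi-2\delta$ for all $b$. The maps $F'_b$ are uniformly bounded in $C^1$. So we can fix $\a>1$ for which Lemma \ref{l-gap} holds and $E_\a(F'_b)\le8\pi-\delta$ for all $b$.

By the Palais-Smale condition, $\|dE_\a\|$ has a positive lower bound on $\{4\pi+\delta\le E_\a\le8\pi-\delta\}$. The usual deformation lemma \cite[Chapter II, \S3]{St} gives a deformation of $\{E_\a\le8\pi-\delta\}$ into $\{E_\a\le4\pi+2\delta\}$, which fixes $\{E_\a\le4\pi+\delta\}$ pointwise. The compact group $O(3)$ acts continuously on $W^{1,2\a}$ by linear isometries and preserves $E_\a$. After averaging the pseudo-gradient field over $O(3)$, the deformation is equivariant. It can therefore be applied to all fibers at once.

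Since $W^{1,2\a}$ embeds in $C^0$, we obtain a homotopy from $F'$ to a continuous map $F'':S(\gamma)\to\Sp^n$ with $E(F''_b)\le4\pi+\delta_0$ for all $b$. Constant maps are not moved in either step.

\emph{Step 3: the extension.} Put $A_b=PF''_b$. This is well defined because $P$ is $O(3)$-equivariant, and (i) holds. The set $Z$ is compact. By Lemma \ref{l-zero} it meets each fiber at most once, which gives (ii).

For $b\in Y$ let $z_b$ be the zero of $A_b$, and let $L_b$ be the differential of $A_b$ at $z_b$. Both are continuous in $b$, and $L_b$ is injective by Lemma \ref{l-zero}. For $x\in S(\gamma)_b$ and $0<t\le1$, the vector
$$
t^{-1}A_b\big(z_b+t(x-z_b)\big)
$$
is nonzero. It equals $F''_b(x)$ at $t=1$ and tends uniformly to $L_b(x-z_b)$ as $t\to0$. Finally $L_b(x-sz_b)\ne0$ for $0\le s\le1$, since $|z_b|<1$. This proves (iii).
\end{proof}

\subsection{The relation in $KO$-theory}

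Let $\iota_k\in KO^k(D^k,\Sp^{k-1})$ be the $k$-fold suspension of $1$. For $f:\Sp^m\to\Sp^n$, let $\hat f:\R^{m+1}\to\R^{n+1}$ be the extension which is homogeneous of degree one. The $KO$-degree is given by
$$
\hat f^*\iota_{n+1}=\kappa(f)\,\iota_{m+1}.
$$
If $m=n$, it is the ordinary degree. A \emph{round two-sphere} in $\Sp^m$ is a two-sphere cut out by an affine $3$-plane.

\begin{thm}\label{t-main}
Let $m\ge n\ge3$ and let $f:\Sp^m\to\Sp^n$ be smooth. Suppose that $\Area(f|_\Sigma)<8\pi$ for every round two-sphere $\Sigma\subset\Sp^m$.
\begin{enumerate}
\item[(i)] If $m=n$ is even, then $\deg f\in\{0,1,-1\}$.
\item[(ii)] If $m=n$ is odd, then $2^{\phi(n)}$ divides $(\deg f)^3-\deg f$.
\item[(iii)] If $m>n$, then $\kappa(f)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $G,\gamma,\nu$ be as in Lemma \ref{l-push}. We keep the same letters for pullbacks of these bundles. Put $N=D(\nu)$ and $\mathcal D=D(\nu)\times_GD(\gamma)$, so that $\mathcal D$ is the ball bundle of $\gamma$ over $N$. Define
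$$
q:\mathcal D\to D^{m+1},\qquad q(v,z)=v+\sqrt{1-|v|^2}\,z .
$$
Then $q$ maps $\partial\mathcal D$ to $\Sp^m$. Together with the projection to $G$, it identifies the interior of $\mathcal D$ with $G\times\operatorname{int}D^{m+1}$. Hence
\begin{equation}\label{e-Thom}
KO^*(G)\longrightarrow KO^{*+m+1}(\mathcal D,\partial\mathcal D),\qquad\xi\longmapsto\xi\cdot q^*\iota_{m+1}
\end{equation}
is an isomorphism.

Over $|v|<1$, the map $q$ parametrizes a round two-sphere on each fiber of $S(\gamma)$. Over $|v|=1$ it is constant on the fibers. So Proposition \ref{p-family} applies to $F=f\circ q|_{S(\gamma)}$. Let $A,Z,Y,L$ be the resulting objects. Note that $Z$ lies in the interior of $\mathcal D$.

\medskip
\noindent\textbf{Claim 1.} \emph{If $\xi\in KO(G)$ pulls back to zero on $Y$, then $\kappa(f)\,\xi=0$ in $KO^*(G)$.}
\medskip

By Proposition \ref{p-family}(i), $A$ and $f\circ q$ are homotopic as maps $\partial\mathcal D\to\Sp^n$. Thus $A$ and $\hat f\circ q$ are homotopic as maps of pairs $(\mathcal D,\partial\mathcal D)\to(\R^{n+1},\R^{n+1}\setminus\{0\})$, and
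$$
A^*\iota_{n+1}=\kappa(f)\,q^*\iota_{m+1}.
$$
The class $\xi$ vanishes on the compact set $Z\cong Y$. It therefore vanishes on a compact neighborhood $K$ of $Z$ in the interior of $\mathcal D$. Let $K'$ be the closure of $\mathcal D\setminus K$. Then $\xi$ lifts to $KO(\mathcal D,K)$. Since $A$ has no zero on $K'$, the class $A^*\iota_{n+1}$ lifts to $KO^{n+1}(\mathcal D,K')$. Their product comes from $KO^{n+1}(\mathcal D,K\cup K')=0$. Hence $\kappa(f)\,\xi\cdot q^*\iota_{m+1}=0$, and the claim follows from \eqref{e-Thom}.

\medskip
Over $Y$, let $\nu'$ be the orthogonal complement of $L(\gamma)$ in $\R^{n+1}$. The bundles $\nu$ and $\nu'\oplus\R^{m-n}$ both have rank $m-2$, and both have class $m+1-[\gamma]$ in $KO(Y)$. Consequently, in $KO(Y)$,
\begin{equation}\label{e-stable}
\Lambda(\nu)=\Lambda(\nu'\oplus\R^{m-n})=
\begin{cases}
0,&m>n,\\
\Lambda(\nu'),&m=n.
\end{cases}
\end{equation}

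Suppose $m>n$. By Claim 1, $\kappa(f)\Lambda(\nu)=0$ in $KO^*(G)$. Lemma \ref{l-push} then gives $\kappa(f)(1+(-1)^m\ell)=0$. The positive stable stems are finite, so $\kappa(f)$ is torsion. By Lemma \ref{l-RP}(ii) it is zero. This proves (iii).

From now on let $m=n$ and $d=\deg f$. The next claim is the self-intersection formula.

\medskip
\noindent\textbf{Claim 2.} \emph{In $KO(Y)$ we have $\Lambda(\nu')=d^2\Lambda(\nu)$.}
\medskip

For a real vector space $W$, identify $W\times W$ with $W_\C$ by $(a,b)\mapsto(a+b)+i(a-b)$. Exchanging the two factors then corresponds to conjugation. Given any map $T:S(\gamma)|_Y\to\R^{n+1}\setminus\{0\}$, let $\hat T:\gamma|_Y\to\R^{n+1}$ be its homogeneous extension of degree one. The fiberwise product
$$
\hat T\times\hat T:\gamma_\C|_Y\to\C^{n+1}
$$
is proper and commutes with conjugation. Let $\beta$ be the Thom class which generates $KR_c(\C^{n+1})\cong\Z$. Define $\theta(T)\in KO(Y)$ by
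$$
(\hat T\times\hat T)^*\beta=\theta(T)\,\beta_\gamma .
$$
It depends only on the homotopy class of $T$, and it has two further properties.

First, suppose $T$ is linear and injective on each fiber. Then $\hat T\times\hat T=T\otimes\C$. Multiplicativity of Thom classes for the splitting $\R^{n+1}=T(\gamma)\oplus T(\gamma)^\perp$ gives
$$
\theta(T)=\Lambda\big(T(\gamma)^\perp\big).
$$

Second, if $T$ takes values in $\Sp^n$, then $\theta(f\circ T)=d^2\theta(T)$. Indeed, $(\hat f\times\hat f)^*\beta=c\beta$ for some integer $c$. Forgetting the involution shows that $c$ is the degree of $\hat f\times\hat f$, which is $d^2$.

Replacing $v$ by $tv$ shows that $q|_{S(\gamma)}$ is homotopic to the linear inclusion of $\gamma$ in $\R^{n+1}$. Hence $\theta(F)=d^2\Lambda(\nu)$. On the other hand, Proposition \ref{p-family}(iii) gives $\theta(F)=\theta(L)=\Lambda(\nu')$. This proves Claim 2.

\medskip
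By \eqref{e-stable} and Claim 2, the class $(d^2-1)\Lambda(\nu)$ vanishes on $Y$. By Claim 1, $(d^3-d)\Lambda(\nu)=0$ in $KO(G)$. Applying Lemma \ref{l-push}, we conclude that
$$
(d^3-d)\big(1+(-1)^n\ell\big)=0\quad\text{in }KO(\RP^n).
$$
Now (i) and (ii) follow from Lemma \ref{l-RP}(i).
\end{proof}

\subsection{Maps with $2$-dilation less than two}

A round two-sphere has area at most $4\pi$. So Theorem \ref{t-main} applies whenever $\Dil_2(f)<2$.

\begin{proof}[Proof of Theorem \ref{t-intro-1}]
The estimate \eqref{e-volume} follows by integrating the Jacobian, because $(\lambda_1\cdots\lambda_n)^{n-1}=\prod_{i<j}\lambda_i\lambda_j$. It settles $n=2$. For even $n\ge4$, apply Theorem \ref{t-main}(i). For odd $n$, the congruence is Theorem \ref{t-main}(ii). If $n=3$, then \eqref{e-volume} gives $|d|\le2$. Since $2^{\phi(3)}=4$ does not divide $6$, the degrees $\pm2$ do not occur.

It remains to prove the last assertion of (ii) for odd $n\ge5$. Write $\phi=\phi(n)$, so that $\phi\ge3$ and $\phi\ge\frac{n-1}2$. Suppose $|d|\ge2$. If $d$ is even, then $2^\phi$ divides $d$. If $d$ is odd, then $d\equiv\pm1\pmod{2^{\phi-1}}$. In both cases
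$$
|d|\ge2^{\phi-1}-1\ge\tfrac34\cdot2^{(n-3)/2}>2^{(n-4)/2}.
$$
By \eqref{e-volume}, this forces $\Dil_2(f)>2^{1-4/n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-intro}]
For $d=2$ we have $d^3-d=6$, and $\phi(n)\ge2$ for all $n\ge2$. So Theorem \ref{t-intro-1} shows that the infimum is at least $2$.

For the reverse inequality, write the points of $\Sp^n\subset\C\times\R^{n-1}$ as $(\sin t\,e^{i\vartheta},\cos t\,y)$, with $0\le t\le\frac\pi2$ and $y\in\Sp^{n-2}$. For small $\e>0$ choose a smooth function $\psi$ which vanishes near $0$ and equals $t$ for $t\ge\e$, with $0\le\psi\le t$ and $0\le\psi'\le1+\e$. The map
$$
(\sin t\,e^{i\vartheta},\cos t\,y)\longmapsto\big(\sin\psi(t)\,e^{2i\vartheta},\cos\psi(t)\,y\big)
$$
is smooth and has degree two. One of its singular values is $2\sin\psi/\sin t\le2$. The others are $\psi'$ and $\cos\psi/\cos t$, which are at most $1+\e$. Hence its $2$-dilation is at most $2+2\e$.
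\end{proof}

\begin{proof}[Proof of Theorem \ref{t-intro-2}]
The first assertion is Theorem \ref{t-main}(iii). For $n\ge3$, the groups $\pi_{n+1}(\Sp^n)$ and $\pi_{n+2}(\Sp^n)$ have order two. Their generators stabilize to $\eta$ and $\eta^2$, so $\kappa$ is injective on both.
\end{proof}

\begin{rem}\label{r-left}
Let $n\ge5$ be odd, and suppose $\Dil_2(f)<2$ and $|d|\ge2$. The congruence and \eqref{e-volume} leave only $|d|=2^{(n-1)/2}\pm1$ when $n\not\equiv7\pmod8$. When $n\equiv7\pmod8$ they leave at most six values of $|d|$. We do not know whether any of these degrees occurs.
\end{rem}

\end{document}
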